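\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}

\begin{document}
\title[Real zeros of Hecke cusp forms]
{Real zeros of holomorphic Hecke cusp forms outside a very thin set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hecke cusp form of weight $k$ for $SL_2(\mathbb{Z})$. Ghosh and Sarnak have
conjectured that the number of real zeros of $f$ is of order $\sqrt{k}\log k$. In this paper, we
prove unconditionally that $f$ has at least $\sqrt{k}/(\log k)^A$ zeros on each of the lines
$\Re(z)=0$ and $\Re(z)=1/2$, with only $O(\log\log K)$ exceptions among the $\asymp K^2$ forms
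of weight at most $K$. We also prove that every form of large weight has at least
$k^{1/4}/(\log k)^A$ zeros on the line $\Re(z)=1/2$. This doubles the exponent obtained by
Matom\"aki.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{GS}, Ghosh and Sarnak began the study of those zeros of a Hecke cusp form which lie on
the three geodesic segments
$$
\delta_1=\{iy: y\ge 1\},\qquad
\delta_2=\Big\{\tfrac12+iy: y\ge \tfrac{\sqrt3}{2}\Big\},\qquad
\delta_3=\Big\{e^{i\theta}:\tfrac{\pi}{3}\le\theta\le\tfrac{\pi}{2}\Big\}.
$$
They called these the real zeros, and showed that a form of weight $k$ has
$\gg k^{\frac14-\frac1{80}-\epsilon}$ of them. Matom\"aki \cite{M} sharpened this as follows.
\begin{thm}\label{matomaki}
Let $\epsilon>0$. Every Hecke cusp form for $SL_2(\mathbb{Z})$ of large weight $k$ has
\begin{enumerate}
\item[(i)] $\gg k^{\frac14-\epsilon}$ zeros on $\delta_1$,
\item[(ii)] $\gg k^{\frac18-\epsilon}$ zeros on $\delta_2$.
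\end{enumerate}
\end{thm}
On the basis of a random model, Ghosh and Sarnak conjectured that the true number of real zeros
is of order $\sqrt{k}\log k$. Our purpose is to obtain the conjectured exponent $1/2$ on each
of $\delta_1$ and $\delta_2$ for all but extremely few forms.

Let $H_k$ be the set of normalized Hecke cusp forms of weight $k$ for $SL_2(\mathbb{Z})$. For
$f\in H_k$, we write
$$
f(z)=\sum_{n=1}^{\infty}\lambda_f(n)n^{\frac{k-1}{2}}e^{2\pi inz}.
$$
The function $\lambda_f$ is real and multiplicative, and Deligne's theorem \cite{D} gives
$|\lambda_f(n)|\le d(n)$. The form $f$ has $k/12+O(1)$ zeros in a fundamental domain. By the
work of Rudnick \cite{R} and of Holowinsky and Soundararajan \cite{HS}, they become
equidistributed as $k\to\infty$. Near the cusp, Ghosh and Sarnak proved that the number of zeros
with $\Im(z)\ge Y$ is $\asymp k/Y$, provided that $Y/\sqrt{k\log k}$ and $k/Y$ are large. They
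expect almost all of these zeros to be real. For $j=1,2$, let $N_j(f,Y)$ denote the number of
zeros of $f$ on $\delta_j$ with $\Im(z)\ge Y$.

Lester, Matom\"aki and Radziwi\l\l{} \cite{LMR} have shown that $N_j(f,Y)\gg_\epsilon k/Y$ in
this range for a proportion $1-\epsilon$ of the forms in $H_k$. They also have results for
individual forms under the generalized Lindel\"of hypothesis. In half-integral weight,
J\"a\"asaari \cite{J} has recently treated a positive proportion of the forms. In our first
theorem, the number of exceptions is bounded, even when the weight runs over the whole interval
$[K,K^2]$.

\begin{thm}\label{main}
For $0<\epsilon\le 1/2$, there are constants $A$ and $C$, depending only on $\epsilon$, with the
following property. For every $K\ge 12$, all but at most $C$ of the forms
$f\in\bigcup_{K\le k\le K^2}H_k$ satisfy
$$
N_j(f,Y)\ge \frac{k}{Y(\log k)^{A}}\qquad (j=1,2)
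$$
for all $Y$ with $\sqrt{k}\le Y\le k^{1-\epsilon}$. In particular, with $A$ absolute, all but
$O(\log\log K)$ Hecke cusp forms of weight $k\le K$ have at least $\sqrt{k}/(\log k)^A$ zeros on
each of $\delta_1$ and $\delta_2$.
\end{thm}

The last assertion follows by taking $\epsilon=1/2$ and covering $[12,K]$ by $O(\log\log K)$
intervals of the form $[K_0,K_0^2]$. Our second theorem has no exceptions, and it doubles the
exponent in part (ii) of \thmref{matomaki}.

\begin{thm}\label{every}
There is an absolute constant $A$ such that for $0<\epsilon\le 1/2$, $k\ge k_0(\epsilon)$ and
$\sqrt{k}\le Y\le k^{1-\epsilon}$, every $f\in H_k$ satisfies
$$
N_2(f,Y)\ge \Big(\frac{k}{Y}\Big)^{1/2}\frac{1}{(\log k)^{A}}.
$$
In particular, every Hecke cusp form of large weight $k$ has at least $k^{1/4}/(\log k)^A$ zeros
on $\delta_2$.
\end{thm}

\begin{rmk}
Since there are only $O(k/Y)$ zeros above the height $Y$ when $Y/\sqrt{k\log k}$ is large, the
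bound in \thmref{main} is best possible apart from the logarithm. We do not prove the full
conjecture of Ghosh and Sarnak. What remains open is described in the last section.
\end{rmk}

As in \cite{GS} and \cite{M}, we detect real zeros through sign changes of $\lambda_f(n)$ and
$(-1)^n\lambda_f(n)$ for $n$ below $\sqrt{k}$. The point of our argument is that it needs very
little information about $f$. For \thmref{main}, it is enough to know the first and second
moments of $\lambda_f(p)$ to within a fixed error, in a single range $y<p\le y^2$. This can be
supplied with boundedly many exceptions. For \thmref{every}, the Hecke relations and Deligne's
bound suffice.

\section{Preparatory results}
We begin with the passage from coefficients to zeros, which is due to Ghosh and Sarnak
\cite{GS}. We include a proof of the version that we use.

\begin{lem}\label{zeros}
Let $k$ be large, $f\in H_k$ and $Y\ge\sqrt{k}$. Suppose that $l\le k/(Y\log k)$ and
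$|\lambda_f(l)|\ge 1/k$. Put $y_l=(k-1)/(4\pi l)$. Then $y_l\ge Y$, and the real numbers
$f(iy_l)$ and $f(\frac12+iy_l)$ have the signs of $\lambda_f(l)$ and $(-1)^l\lambda_f(l)$
respectively.
\end{lem}
\begin{proof}
The first assertion is clear. With $\psi(u)=u-1-\log u$, we have
$$
\Big(\frac{e}{l}\Big)^{\frac{k-1}{2}}f(x+iy_l)=
\sum_{n=1}^{\infty}\lambda_f(n)e^{2\pi inx}\exp\Big(-\frac{k-1}{2}\,\psi\Big(\frac nl\Big)\Big).
$$
Let $n=l+h$ with $h\ne0$. Since $\psi(u)\ge (u-1)^2/(2\max\{1,u\})$ and $\max\{l,n\}\le 2l|h|$,
we get $\psi(n/l)\ge |h|/(4l^2)$. Moreover $l\le\sqrt{k}/\log k$. Hence the terms with $n\ne l$
contribute at most
$$
\sum_{h\ne0}2l|h|\exp\big(-|h|(\log k)^2/9\big)=o(1/k).\qedhere
$$
\end{proof}

We shall use some standard mean value estimates. A set of real numbers is called well-spaced if
any two of its elements differ by at least $1$. Let $D(t)=\sum_{n\le N}a_nn^{it}$, let $T\ge1$,
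and let $\mathcal{T}\subset[-T,T]$ be well-spaced. By \cite[Theorems 9.1, 9.4 and 9.6]{IK},
\begin{align}
\int_{-T}^{T}|D(t)|^2dt&\ll (N+T)\sum_{n}|a_n|^2,\label{mean1}\\
\sum_{t\in\mathcal{T}}|D(t)|^2&\ll (N+T)\log(2N)\sum_{n}|a_n|^2,\label{mean2}\\
\sum_{t\in\mathcal{T}}|D(t)|^2&\ll (N+|\mathcal{T}|\sqrt{T})\log(2T)\sum_{n}|a_n|^2.\label{mean3}
\end{align}
We also need Bombieri's inequality
\begin{equation}\label{bombieri}
\sum_{i}|\langle b,v_i\rangle|^2\le \|b\|^2\max_i\sum_{j}|\langle v_i,v_j\rangle|,
\end{equation}
which holds for finitely many vectors $b,v_1,v_2,\dots$ in an inner product space.

The next proposition bounds the exceptional set. Its proof is Linnik's method, which was brought
to automorphic forms by Duke and Kowalski \cite{DK}. The use of sieve weights to avoid
logarithmic losses in this setting appears in \cite{BTZ} and \cite{TZ}.

\begin{prop}\label{linnik}
Fix $0<\kappa\le1$. Let $K$ be large and $K^\kappa/2\le y\le K^\kappa$. Then all but
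$O_\kappa(1)$ of the forms $f\in\bigcup_{k\le K^2}H_k$ satisfy
\begin{equation}\label{moments}
\Big|\sum_{y<p\le y^2}\frac{\lambda_f(p)}{p}\Big|\le\frac1{100}
\qquad\mbox{and}\qquad
\Big|\sum_{y<p\le y^2}\frac{\lambda_f(p)^2-1}{p}\Big|\le\frac1{100}.
\end{equation}
\end{prop}
\begin{proof}
For the first sum, let $\pi_f$ be the cuspidal representation attached to $f$ and put
$a_f(p)=\lambda_f(p)$. For the second, let $\pi_f$ be its symmetric square, which is cuspidal by
\cite{GJ}, and put $a_f(p)=\lambda_f(p)^2-1$. In both cases $|a_f(p)|\le3$. We extend $a_f$ to a
multiplicative function supported on the squarefree integers.

The representations $\pi_f$ are self-dual, of conductor one, and pairwise distinct. For the
symmetric squares, distinctness follows from Ramakrishnan's appendix to \cite{DK}: two forms
with the same symmetric square are twists of each other, and in level one the twist must be
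trivial. So for $f\ne g$, the Rankin-Selberg $L$-function $L(s,\pi_f\times\pi_g)$ is entire
(see \cite{JPS} and \cite{MW}). Its degree is at most $9$, its Satake parameters have modulus
one, and its archimedean parameters are $O(K^2)$. The convexity bound gives
\begin{equation}\label{convexity}
L(s,\pi_f\times\pi_g)\ll K^4|s|^2\qquad\mbox{for}\quad \Re(s)\ge 3/4.
\end{equation}
For squarefree $d$, a comparison of Euler factors shows that
\begin{equation}\label{euler}
\sum_{d\mid n}\frac{a_f(n)a_g(n)}{n^s}=L(s,\pi_f\times\pi_g)G_d(s),
\end{equation}
where $G_d(s)$ is holomorphic for $\Re(s)>1/2$ and $G_d(s)\ll d^{-3/4}e^{O(\omega(d))}\ll1$ for
$\Re(s)\ge3/4$.

Fix a smooth function $V$ supported in $[-1,1]$ with $0\le V\le1$ and $V(0)=1$. Put
$r=\lceil101/\kappa\rceil$ and $Z=y^r\ge K^{100}$, and define
$$
\nu(n)=\Big(\sum_{d\mid n}\mu(d)V\Big(\frac{\log d}{\log y}\Big)\Big)^2,\qquad
W(n)=e^{-n/Z^2}-e^{-2n/Z}>0.
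$$
We use the inner product $\langle a,b\rangle=\sum_n a(n)\overline{b(n)}\nu(n)W(n)/n$. The
Mellin transform of $W$ is $\Gamma(s)(Z^{2s}-(Z/2)^s)$, which is holomorphic for $\Re(s)>-1$. We
expand $\nu$, apply Mellin inversion and move the contour to $\Re(s)=-1/4$. By
\eqref{convexity} and \eqref{euler}, this gives
\begin{equation}\label{offdiagonal}
\langle a_f,a_g\rangle\ll y^2K^4Z^{-1/4}\ll K^{-19}\qquad(f\ne g).
\end{equation}

For the diagonal, write $V(v)=\int_{\mathbb{R}}\widehat V(\xi)e^{i\xi v}d\xi$, where
$\widehat V$ decays rapidly. By the Cauchy-Schwarz inequality,
$$
\nu(n)\ll\int_{\mathbb{R}}|\widehat V(\xi)|\prod_{p\mid n}\big|1-p^{i\xi/\log y}\big|^2d\xi.
$$
Since $W(n)\le e^{2r}n^{-1/\log y}$, it follows that
$$
\langle a_f,a_f\rangle\ll_r\int_{\mathbb{R}}|\widehat V(\xi)|
\exp\Big(9\sum_p\frac{\min\{4,(\xi\log p/\log y)^2\}}{p^{1+1/\log y}}\Big)d\xi.
$$
Splitting the sum over $p$ at $y^{1/(1+|\xi|)}$ and at $y$, we see from Mertens' estimates that
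it is at most $4\log(1+|\xi|)+O(1)$. Thus $\langle a_f,a_f\rangle\ll_r1$. There are at most
$K^4$ forms, so \eqref{bombieri} and \eqref{offdiagonal} yield
$\sum_f|\langle b,a_f\rangle|^2\ll_r\|b\|^2$ for every $b$.

Let $\mathcal{N}$ be the set of products of $r$ distinct primes from $(y,y^2]$. For
$n\in\mathcal{N}$, we have $\nu(n)=1$ and $W(n)\ge e^{-1}-e^{-2}$. Take $b=1/W$ on $\mathcal{N}$
and $b=0$ elsewhere. Then $\|b\|\ll1$, while
$$
\langle b,a_f\rangle=\sum_{n\in\mathcal{N}}\frac{a_f(n)}{n}
=\frac{1}{r!}\Big(\sum_{y<p\le y^2}\frac{a_f(p)}{p}\Big)^r+O_r\Big(\frac1y\Big).
$$
Hence the sum over $p$ exceeds $1/100$ in absolute value for only $O_r(1)$ forms.
\end{proof}

We now come to our main tool. Let $0<c\le1$. By a \emph{$c$-block at $Q$}, we mean a set of at
least $cQ/\log Q$ primes in $(Q,2Q]$. Given a finite list of blocks, with repetitions allowed,
we choose one prime from each, uniformly and independently. The product of these primes is
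called the \emph{random product} of the list. For the empty list it is $1$. The following
proposition says that two random products of about the same size interlace very often, as soon
as their lists have enough blocks in common.

\begin{prop}\label{interlace}
For $0<c\le1$ and $H\ge1$, there is an integer $J_0=J_0(c,H)\ge4$ with the following property.
Let $0<\eta<1$ and $\Lambda\ge1$, put $B=1+1/\eta$, and let $X$ be large in terms of
$c,H,\eta,\Lambda$. Let $m,u_1,u_2$ be the random products of three lists of $c$-blocks, all at
points $Q\ge X^\eta$, the first list having at least $J_0$ members. Let $p_0$ be a random prime
from a $c$-block at $Q_0=(\log X)^{20(B+1)}$. Let $1/2\le\theta\le2$ and $h\in\mathbb{R}$, and
suppose that for all possible values of $m,u_1,u_2$,
\begin{enumerate}
\item[(i)] $X/\Lambda\le mu_j\le X$ for $j=1,2$,
\item[(ii)] $|h+\log(u_1/u_2)|\le H$.
\end{enumerate}
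Then there are at least $X(\log X)^{-4B-3}$ disjoint intervals, each containing a value of
$$
Z_1=h+\theta\log p_0+\log(mu_1)\quad\mbox{and a value of}\quad Z_2=\theta\log p_0'+\log(m'u_2)
$$
for which $mu_1$ and $m'u_2$ are squarefree. Here $p_0'$ and $m'$ are independent copies of
$p_0$ and $m$.
\end{prop}

The proof separates frequencies according to the size of a short prime polynomial. This device
is due to Matom\"aki and Radziwi\l\l{} \cite{MR}, and it was adapted to almost primes by
Ter\"av\"ainen \cite{T}. We need a lemma, whose parts (a) and (c) are variants of lemmas in
\cite{MR}. To a block $\mathcal{P}$, we attach the polynomial
$$
P(t)=\frac{1}{|\mathcal{P}|}\sum_{p\in\mathcal{P}}p^{it}.
$$

\begin{lem}\label{primes}
Let $\mathcal{P}$ be a $c$-block at $Q$, where $2\le Q\le X$.
\begin{enumerate}
\item[(a)] If $\mathcal{T}\subset[-2X,2X]$ is well-spaced and $|P(t)|\ge1/U$ on $\mathcal{T}$,
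then
$$
|\mathcal{T}|\ll(\log X)\big(4c^{-1}U^2\log X\big)^{\lceil\log X/\log Q\rceil}.
$$
\item[(b)] For $t_0>0$, there is $\rho=\rho(c,t_0)<1$ such that $|P(t)|\le\rho$ for
$t_0\le|t|\le X$, provided that $Q\ge X^\eta$ and $X$ is large in terms of $c,t_0,\eta$.
\item[(c)] Let $\mathcal{E}$ be the set of $t\in[-X,X]$ with $|P(t)|\ge(\log X)^{-C}$. If
$Q\ge X^\eta$ and $X$ is large in terms of $c,C,\eta$, then
$\int_{\mathcal{E}}|P(t)|^2dt\ll1/c$, with an absolute implied constant.
\end{enumerate}
\end{lem}
\begin{proof}
Let $n=\lceil\log X/\log Q\rceil$, so that $X\le(2Q)^n\le X^4$ and $n\log Q\le2\log X$. The
coefficients of $P(t)^n$ are non-negative, have sum $1$, and do not exceed
$n!\,|\mathcal{P}|^{-n}$. Therefore \eqref{mean2} gives
$$
|\mathcal{T}|U^{-2n}\ll(2Q)^n(\log X)\Big(\frac{n\log Q}{cQ}\Big)^n
\le(\log X)\Big(\frac{4\log X}{c}\Big)^n,
$$
which is (a).

For the other parts, put $w(p)=(1-p/(4Q))\log p$ for $p\le4Q$. For any fixed $C'$, and uniformly
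for $X^\eta\le Q\le X$ and $|\tau|\le X^2$, we have
\begin{equation}\label{vk}
\sum_{p\le4Q}w(p)p^{i\tau}=\frac{(4Q)^{1+i\tau}}{(1+i\tau)(2+i\tau)}
+O_{\eta,C'}\Big(\frac{Q}{(\log X)^{C'}}\Big).
\end{equation}
This is the usual consequence of Perron's formula and the Vinogradov-Korobov zero-free region
for $\zeta(s)$ (see \cite[Chapter 8]{IK}). We also note that $1/|\mathcal{P}|\le2w(p)/(cQ)$ for
$p\in\mathcal{P}$.

Let $M\ge1$ be an integer and $\alpha\in\mathbb{R}$. By majorizing with the Fej\'er kernel and
using \eqref{vk}, we find that for $t_0\le|t|\le X$, the proportion of $p\in\mathcal{P}$ with
$t\log p$ within $1/M$ of $\alpha$ modulo $2\pi$ is
$$
\ll\frac{1}{cQM}\sum_{|j|<M}\Big|\sum_{p\le4Q}w(p)p^{ijt}\Big|
\ll\frac{1}{cM}\Big(\sum_{j\in\mathbb{Z}}\frac{1}{1+j^2t_0^2}+o(1)\Big).
$$
We choose $M=M(c,t_0)$ so that this proportion is at most $1/2$. Taking $\alpha=\arg P(t)$, we
get (b) with $\rho=(1+\cos(1/M))/2$.

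For (c), cut $\mathbb{R}$ into unit intervals and separate those of odd and even index. It is
then enough to bound $\sum_{t\in\mathcal{T}}|P(t)|^2$ for well-spaced
$\mathcal{T}\subset\mathcal{E}$. By (a), we have $|\mathcal{T}|\le(\log X)^{O_{C,\eta}(1)}$. We
apply \eqref{bombieri} to functions on the primes $p\le4Q$ with the weight $w$. Take
$v_t(p)=p^{-it}$, and take $b(p)=1/(|\mathcal{P}|w(p))$ on $\mathcal{P}$ and $b(p)=0$ elsewhere.
Then $\langle b,v_t\rangle=P(t)$ and $\|b\|^2\le2/(cQ)$. By \eqref{vk} with $C'$ large, we have
$\sum_{t'\in\mathcal{T}}|\langle v_t,v_{t'}\rangle|\ll Q$. This gives (c).
\end{proof}

\begin{proof}[Proof of \propref{interlace}]
We take $p_0,p_0',m,m',u_1,u_2$ to be independent. Let $P_0$ be the polynomial attached to the
block at $Q_0$, and let $P_1,\dots,P_J$ be those attached to the blocks of $m$. We number them
so that the point $Q_1$ of the first block is the least. As $J\ge4$, we have $Q_1\le X^{1/4}$.
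Put $D_j(t)=\mathbb{E}\,(mu_j)^{it}$.

The product $mu_j$ has $n\le1/\eta$ prime factors. By (i), it takes any given value with
probability at most
\begin{equation}\label{point}
n!\Big(\frac{2\log X}{c}\Big)^n\frac{\Lambda}{X}\le\frac{(\log X)^B}{X}.
\end{equation}
In the same way, the Dirichlet polynomial $D_j/P_1$ has length at most $X/Q_1$ and coefficients
at most $Q_1(\log X)^B/X$. The logarithms of distinct positive integers up to $X$ differ by at
least $1/X$. Hence for every interval $I$ of length $|I|\ge1/X$,
\begin{equation}\label{spread}
\mathbb{P}(Z_j\in I)\ll|I|(\log X)^B.
\end{equation}

Let $\phi(v)=(\sin(v/2)/(v/2))^2=\int_{-1}^1(1-|s|)e^{isv}ds$. Then
\begin{equation}\label{pair}
X\,\mathbb{E}\,\phi\big(X(Z_1-Z_2)\big)=\int_{-X}^{X}\Big(1-\frac{|t|}{X}\Big)
|P_0(\theta t)|^2\prod_{i=1}^{J}|P_i(t)|^2\;\gamma(t)\,dt,
\end{equation}
where $\gamma(t)=\mathbb{E}\cos\big(t(h+\log(u_1/u_2))\big)$. By (ii), we have $\gamma(t)\ge1/2$
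for $|t|\le1/H$, so the integrand is non-negative there. Every block satisfies
$|P(t)|\ge\Re(Q^{-it}P(t))\ge1-t^2/2$. Thus the integrand is $\gg1$ for $|t|\le1/(HJ)$, and the
range $|t|\le1/H$ contributes $\gg1/(HJ)$, with an absolute constant.

For $1/H<|t|\le X$, the integrand is at most $|P_0(\theta t)|^2(|D_1(t)|^2+|D_2(t)|^2)$ in
absolute value. We cover this range by three sets.

On the set where $|P_0(\theta t)|\le(\log X)^{-B}$, we use \eqref{mean1} and \eqref{point}. The
contribution is $\ll(\log X)^{-2B}(\log X)^B=o(1)$.

Next, consider the set where $|P_0(\theta t)|>(\log X)^{-B}$ and $|P_1(t)|\le(\log X)^{-B-1}$.
Let $\mathcal{T}$ be a well-spaced subset of it. Then $\theta\mathcal{T}$ is a union of two
well-spaced subsets of $[-2X,2X]$. By \lemref{primes}(a) and the choice of $Q_0$, we have
$|\mathcal{T}|\le X^{1/10+o(1)}$. Now \eqref{mean3}, applied to $D_j/P_1$, gives
$$
\sum_{t\in\mathcal{T}}|D_j(t)|^2\ll(\log X)^{-2B-2}
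\Big(\frac{X}{Q_1}+|\mathcal{T}|\sqrt X\Big)\frac{Q_1(\log X)^{B+1}}{X}\ll(\log X)^{-B-1}.
$$
Cutting into unit intervals as before, we see that this set also contributes $o(1)$.

Finally, on the set where $|P_1(t)|>(\log X)^{-B-1}$, we apply \lemref{primes}(c) to $P_1$ and
\lemref{primes}(b) to $P_2,\dots,P_J$. The contribution is $\ll c^{-1}\rho^{2(J-1)}$, where
$\rho=\rho(c,1/H)<1$ and the implied constant is absolute.

We choose $J_0(c,H)$ so that for all $J\ge J_0$, the last contribution is at most half of the
lower bound found for $|t|\le1/H$. From now on, the implied constants may depend on
$c,H,\eta,\Lambda$. Since $J\le1/\eta$, we have shown that \eqref{pair} is $\gg1$.

Put $R=(\log X)^{B+1}$. As $\phi(v)\le\min\{1,4/v^2\}$, it follows from \eqref{spread} that the
event $|Z_1-Z_2|>R/X$ contributes $O(1/\log X)$ to the left side of \eqref{pair}. Therefore
\begin{equation}\label{close}
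\mathbb{P}\big(|Z_1-Z_2|\le R/X\big)\gg1/X.
\end{equation}
The probability that $mu_1$ is not squarefree is $O(X^{-\eta}\log X)$, and the same is true of
$m'u_2$. By independence and \eqref{spread}, these two events contribute $o(1/X)$ to
\eqref{close}, and we discard them.

Divide $\mathbb{R}$ into consecutive half-open intervals $I_n$ of length $R/X$. By
\eqref{spread}, the outcomes with $Z_1\in I_n$ contribute $\ll X^{-2}(\log X)^{4B+2}$ to
\eqref{close}. So there are $\gg X(\log X)^{-4B-2}$ indices $n$ for which
$I_{n-1}\cup I_n\cup I_{n+1}$ contains values of both $Z_1$ and $Z_2$ of the required kind.
Keeping only the indices in the most popular class modulo $3$ makes these intervals disjoint,
and the proposition follows.
\end{proof}

The blocks that we can find may lie at irregular places. The next lemma allows us to combine
them into a product of prescribed size.

\begin{lem}\label{sums}
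Let $L\ge1$ be an integer and let $\mathcal{A}$ be a set of at least $L/100$ integers in
$[L,2L)$. For every real $x\ge1000L$, the interval $(x-200,x]$ contains a sum of elements of
$\mathcal{A}$, repetitions being allowed.
\end{lem}
\begin{proof}
Fix $a\in\mathcal{A}$ and let $S$ be the image of $\mathcal{A}$ in $\mathbb{Z}/a\mathbb{Z}$.
Then $0\in S$ and $|S|=|\mathcal{A}|>a/200$. Let $G$ be the stabilizer of the $400$-fold sumset
$400S$. Kneser's theorem \cite[Chapter 4]{N} states that
$$
|400S|\ge400|S+G|-399|G|.
$$
If $S\not\subset G$, then $|S+G|\ge2|G|$, and so $|400S|\ge200|S|>a$, which is impossible. Thus
$S\subset G$ and $400S=G$. Write $G=g\mathbb{Z}/a\mathbb{Z}$ with $g\mid a$. Then
$g\le a/|S|<200$, so $(x-200,x]$ contains a multiple $n$ of $g$. It is congruent modulo $a$ to a
sum of $400$ elements of $\mathcal{A}$. This sum is less than $800L\le n$, and we reach $n$ by
adding copies of $a$.
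\end{proof}

Lastly, we record two consequences of the Hecke relations. Observations of this kind are also
used in \cite{GS} and \cite{M}.

\begin{lem}\label{hecke}
Let $f\in H_k$.
\begin{enumerate}
\item[(a)] If $Q$ exceeds an absolute constant, there are $e\in\{1,2\}$ and a $\frac15$-block at
$Q$ on which $\lambda_f(p^e)$ has constant sign and $|\lambda_f(p^e)|\ge1/2$.
\item[(b)] There is $q\in\{4,16,64\}$ with $\lambda_f(q)\ge1/8$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\lambda_f(p^2)=\lambda_f(p)^2-1$, one of the four numbers $\pm\lambda_f(p)$,
$\pm\lambda_f(p^2)$ is at least $1/2$. So (a) follows from the prime number theorem. For (b),
let $s=\lambda_f(2)^2$. Then
$$
\lambda_f(4)=s-1,\qquad\lambda_f(16)=s^2-3s+1,\qquad\lambda_f(64)=s^3-5s^2+6s-1.
$$
We take $q=4$ if $s\ge9/8$, and $q=16$ if $s\le1/4$. On $[1/4,9/8]$, the cubic is concave and
exceeds $1/5$ at both ends, so there we take $q=64$.
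\end{proof}

\section{Proof of \thmref{main}}
Let $J_0=J_0(1/100,1000)$ be as in \propref{interlace}, and put
$$
\kappa=\frac{\epsilon}{2(2003+2J_0)},\qquad\eta=\frac{\kappa}{2},\qquad B=1+\frac1\eta.
$$
By enlarging $C$, we may assume that $K$ is large in terms of $\epsilon$. We write $\log_2$ for
the logarithm to the base $2$. Let $L=\lfloor\kappa\log_2K\rfloor$ and $y=2^L$. In view of
\propref{linnik}, it suffices to prove the bound for each $f\in H_k$, $K\le k\le K^2$, which
satisfies \eqref{moments}.

We first show that both signs occur often at primes. For $|x|\le2$, the polynomial
$$
(x+2)\Big(x-\frac14\Big)=(x^2-1)+\frac74x+\frac12
$$
is at most $7$, and it is positive only if $x>1/4$. We substitute $x=\pm\lambda_f(p)$, divide by
$p$ and sum over $y<p\le y^2$. By \eqref{moments}, for either choice of sign,
\begin{equation}\label{signs}
\sum_{\substack{y<p\le y^2\\ \pm\lambda_f(p)>1/4}}\frac1p
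\ge\frac17\Big(\frac{\log2}{2}-\frac{11}{400}-o(1)\Big)>\frac1{25}.
\end{equation}
For integers $L\le a<2L$, let $\mathcal{P}_a^{\pm}$ be the set of primes in $(2^a,2^{a+1}]$ with
$\pm\lambda_f(p)>1/4$. Let $\mathcal{A}^{\pm}$ be the set of those $a$ for which
$\mathcal{P}_a^{\pm}$ is a $\frac1{100}$-block at $2^a$. The indices outside $\mathcal{A}^\pm$
contribute at most $1/(100\log2)<1/50$ in total to \eqref{signs}, and each index contributes at
most $2/L$. Hence $|\mathcal{A}^{\pm}|\ge L/100$.

Now let $\sqrt k\le Y\le k^{1-\epsilon}$ and put
$$
X=\frac{k}{Y}(\log k)^{-40(B+1)-2},
$$
so that $K^{\epsilon/2}\le X\le K$. Fix $a^-\in\mathcal{A}^-$. By \lemref{sums}, there are sums
$s_1$ and $s_2$ of elements of $\mathcal{A}^+$ such that $a^-+s_1$ and $s_2$ both lie in
$(1002L-200,1002L]$. Let $u_1$ be the random product of $\mathcal{P}^-_{a^-}$ together with the
blocks $\mathcal{P}_a^+$, where $a$ runs over the summands of $s_1$. Let $u_2$ be the random
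product of the blocks $\mathcal{P}_a^+$, where $a$ runs over the summands of $s_2$. Each list
has at most $1002$ members. Thus
$$
1002L-200<\log_2u_j\le1002L+1002,
$$
and therefore $|\log(u_1/u_2)|\le1202\log2<1000$.

To construct $m$, let $x=\log_2X-1002L-2/\kappa$. Since
$\log_2X\ge\epsilon L/(2\kappa)$, we have $x\ge(1000+2J_0)L$. By \lemref{sums}, there is a sum
of elements of $\mathcal{A}^+$ in $(x-200,x]$, and it has at least $J_0$ summands. Let $m$ be
the random product of the corresponding blocks $\mathcal{P}^+_a$. The indices $a$ occurring in
$mu_j$ add up to at most $\log_2X-2/\kappa$. As $\log_2X\le2L/\kappa$, there are at most
$2/\kappa$ of them. It follows that
$$
2^{-400-2/\kappa}X\le mu_j\le X.
$$
All these blocks are at points $2^a\ge K^\kappa/2\ge X^\eta$.

By \lemref{hecke}(a), there are $e_0\in\{1,2\}$ and a $\frac15$-block at
$Q_0=(\log X)^{20(B+1)}$ on which $\lambda_f(p^{e_0})$ has constant sign and modulus at least
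$1/2$. We apply \propref{interlace} with $c=1/100$, $H=1000$, $\theta=e_0$ and $h=0$. After
exponentiating, we obtain at least $X(\log X)^{-4B-3}$ disjoint intervals, each containing two
integers
$$
l_1=p_0^{e_0}mu_1\qquad\mbox{and}\qquad l_2=(p_0')^{e_0}m'u_2,
$$
with $mu_1$ and $m'u_2$ squarefree. The primes $p_0$ and $p_0'$ are smaller than all the other
prime factors. Exactly one prime factor of $mu_1$ has a negative eigenvalue, and no prime factor
of $m'u_2$ does. By multiplicativity,
$$
\lambda_f(l_1)\lambda_f(l_2)<0\qquad\mbox{and}\qquad
|\lambda_f(l_j)|\ge4^{-1-2/\kappa}\ge\frac1k.
$$
Moreover, $l_1$ and $l_2$ are odd, and $l_j\le4Q_0^2X\le k/(Y\log k)$.

By \lemref{zeros}, both $f(iv)$ and $f(\frac12+iv)$ vanish for some $v$ strictly between
$y_{l_1}$ and $y_{l_2}$. Since $l\mapsto y_l$ is monotone, different intervals give different
zeros. Hence
$$
N_j(f,Y)\ge\frac{X}{(\log X)^{4B+3}}\ge\frac{k}{Y(\log k)^{44B+45}}\qquad(j=1,2),
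$$
and \thmref{main} is proved.

\section{Proof of \thmref{every}}
Here we have no information on the signs at primes, and the sign changes will come from the
factor $(-1)^l$ in \lemref{zeros}. Let $J=J_0(1/5,5)$, $\eta=1/(2J)$ and $B=1+1/\eta$, and put
$$
X=\Big(\frac kY\Big)^{1/2}(\log k)^{-20(B+1)-1}.
$$
Then $X\to\infty$ with $k$, uniformly for $\sqrt k\le Y\le k^{1-\epsilon}$.

We apply \lemref{hecke}(a) at $Q=X^{1/J}/2$, which gives an exponent $e$ and a block
$\mathcal{P}$. We apply it again at $Q_0=(\log X)^{20(B+1)}$, which gives an exponent $e_0$ and a
block for $p_0$. Let $m$ be the random product of $J$ copies of $\mathcal{P}$, so that
$2^{-J}X\le m\le X$. Let $u_1=u_2=1$. With $q$ as in \lemref{hecke}(b), we take
$$
\theta=\frac{e_0}{e}\qquad\mbox{and}\qquad h=\frac{\log q}{e}\le5.
$$
The hypotheses of \propref{interlace} hold with $c=1/5$ and $H=5$. Moreover, $eZ_1$ and $eZ_2$
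are the logarithms of the integers
$$
l_1=q\,p_0^{e_0}m^e\qquad\mbox{and}\qquad l_2=(p_0')^{e_0}(m')^e.
$$
So there are at least $X(\log X)^{-4B-3}$ disjoint intervals, each containing such a pair with
$m$ and $m'$ squarefree.

By multiplicativity and the choice of the blocks, $\lambda_f(l_1)$ and $\lambda_f(l_2)$ have the
same sign, and $|\lambda_f(l_j)|\ge2^{-J-4}\ge1/k$. On the other hand, $l_1$ is even and $l_2$
is odd. Also $l_j\le256Q_0^2X^2\le k/(Y\log k)$ for large $k$. By \lemref{zeros}, the function
$f(\frac12+iv)$ changes sign between $v=y_{l_1}$ and $v=y_{l_2}$. We conclude that
$$
N_2(f,Y)\ge\frac{X}{(\log X)^{4B+3}}\ge\Big(\frac kY\Big)^{1/2}\frac{1}{(\log k)^{24B+24}}.
$$
As $B$ is absolute, this is \thmref{every}.

\section{Further remarks}
The proof of \thmref{main} applies to every form of large weight which satisfies
\eqref{moments}, so the exceptional set is empty for large $K$ if these two inequalities always
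hold. On $\delta_2$, even less is needed. Suppose that $c>0$ is fixed, that $\beta>0$ is fixed
and small in terms of $c$, and that $|\lambda_f(p)|\ge c$ on a single $c$-block at $k^\beta$. We
keep the primes of the more frequent sign and run the proof of \thmref{every} with $e=1$, taking
as many copies of this block as \lemref{zeros} permits. This gives $\gg k^{\frac12-2\beta}$
zeros on $\delta_2$.

We are unable to rule out that an individual form has $\lambda_f(p)$ extremely small for all
$p\le\sqrt k$. For such a form, \lemref{zeros} would apply only to squares $l$, and there are
fewer than $k^{1/4}$ of these in its range. Thus the exponent in \thmref{every} is the limit of
the method unless this possibility is excluded. Our arguments also give no upper bound for the
total number of real zeros, and no zeros on $\delta_3$.

\end{document}
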